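\documentclass{amsart}
\usepackage[letterpaper,margin=1.3in]{geometry}
\usepackage{amssymb,mathtools,enumitem,tikz-cd}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Inf}{Inf}

\begin{document}

\title{Failure of the integral Hodge conjecture for arithmetic ball quotients}
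\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact quotient of the complex $n$-ball by a torsion-free arithmetic lattice. We prove that if $n\ge4$, then the integral Hodge conjecture for one-cycles fails on a finite \'etale cover of $X$. The same holds for $n=3$ when $X$ is uniformized by Drinfeld's $p$-adic symmetric space. More generally, for $1\le j\le n/2$ we find torsion classes in the degree $j$ homology of such covers which are not supported on any subvariety of dimension less than $j$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Main result}
Let $\BB^n$ be the complex ball of dimension $n\ge2$. A \emph{ball quotient} is a smooth projective variety $X=\Gamma\backslash\BB^n$, where $\Gamma\subseteq\mathrm{PU}(n,1)$ is a torsion-free cocompact lattice. We call $X$ \emph{arithmetic} if $\Gamma$ is.

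For congruence lattices attached to hermitian spaces, Bergeron--Millson--Moeglin \cite{BMM} proved the rational Hodge conjecture for cycles whose dimension lies outside the open interval $(n/3,2n/3)$. For one-cycles the rational conjecture holds on every variety, and for $n=2$ the Lefschetz $(1,1)$-theorem gives the conjecture with integral coefficients. This leaves the following problem.

\begin{question}\label{question}
Does the integral Hodge conjecture hold for arithmetic ball quotients, at least for one-cycles, or in the range of \cite{BMM}?
\end{question}

On general varieties the integral conjecture is false, by Atiyah--Hirzebruch \cite{AH}. Their topological obstruction does not see one-cycles, as every class in $H_2$ is represented by a map from an oriented surface. Counterexamples for one-cycles were found by degeneration arguments: by Koll\'ar \cite{Kol} on hypersurfaces, by Soul\'e--Voisin \cite{SV} among torsion classes, by Totaro \cite{Tot} over number fields, by Benoist--Ottem \cite{BO} in Kodaira dimension zero, and by Engel--de Gaay Fortman--Schreieder \cite{EGFS} on abelian varieties. In these works one chooses a suitable member of a family, whereas ball quotients are rigid. We know of no earlier counterexample among ball quotients.

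We answer Question~\ref{question} in the negative. For a complex projective variety $Y$, let $N_dH_j(Y,\Z)$ be the sum of the images of $H_j(Z,\Z)$, over all closed algebraic subsets $Z\subseteq Y$ of dimension at most $d$. Thus $N_iH_{2i}(Y,\Z)$ is the group of classes of algebraic $i$-cycles.

\begin{theorem}\label{ThmA}
Let $X$ be an arithmetic ball quotient of dimension $n\ge2$. There is an integer $N\ge1$ with the following property. For every $m\ge1$ prime to $N$, there are a connected finite \'etale cover $Y\to X$ and homomorphisms
\[
\theta_j\colon H_j(Y,\Z)\to\Z/m,\qquad 1\le j\le n/2,
\]
such that
\begin{enumerate}[label=(\roman*)]
\item $\theta_j$ vanishes on $N_{j-1}H_j(Y,\Z)$;
\item $\theta_j$ maps the torsion subgroup of $H_j(Y,\Z)$ onto $\Z/m$.
\end{enumerate}
\end{theorem}

Torsion classes are Hodge classes. Taking $j=2i$ and applying Poincar\'e duality, we obtain:

\begin{corollary}\label{CorA}
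Suppose $n\ge4$ and $1\le i\le n/4$. For $Y$ as above, there is a torsion class $\alpha\in H^{2n-2i}(Y,\Z)$ such that $c\alpha$ is algebraic only if $m\mid c$. In particular, every arithmetic ball quotient of dimension at least $4$ has finite \'etale covers on which the integral Hodge conjecture for one-cycles fails, by an arbitrarily large factor.
\end{corollary}

The range of $j$ is larger in the presence of a $p$-adic uniformization. Let $L/\Q_p$ be a finite extension with residue field $\F_q$, and let $\Omega$ be the complement of the $L$-rational hyperplanes in the analytic space $\mathbb{P}^{n,\an}_L$. If $\Delta\subseteq\mathrm{PGL}_{n+1}(L)$ is a torsion-free cocompact lattice, then $\Delta\backslash\Omega$ is the analytification of a smooth projective variety $X_\Delta$. Its canonical class is ample, and its Chern numbers are proportional to those of $\mathbb{P}^n$ \cite{Mus,Kur}. By Yau's theorem \cite{Yau}, it becomes a ball quotient under any isomorphism $\CC_p\simeq\CC$.

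\begin{theorem}\label{ThmB}
For $X=X_\Delta\otimes_L\CC$ with $n\ge2$, the conclusion of Theorem~\ref{ThmA} holds for all $1\le j\le n-1$, with $N=p\prod_{t=1}^n(q^t-1)$. In particular, the integral Hodge conjecture fails for some ball quotients of dimension $3$.
\end{theorem}

\begin{remark}
We comment on the scope of these results.
\begin{enumerate}[leftmargin=*]
\item The bound in (i) is optimal, since $N_jH_j(Y,\Z)=H_j(Y,\Z)$ by the Lefschetz hyperplane theorem.
\item Theorem~\ref{ThmA} includes lattices attached to division algebras, as well as noncongruence lattices. The proof first treats a connected component of a unitary Shimura variety, so the theorem of \cite{BMM} does not extend to integral coefficients.
\item By Siu's rigidity theorem \cite{Siu}, a homotopy equivalence from a projective manifold $Y'$ to $Y$ is homotopic to a holomorphic or antiholomorphic isomorphism. Hence our classes are non-algebraic on every projective manifold with the homotopy type of $Y$.
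\item Without a $p$-adic uniformization, we do not treat $n=3$, nor cycles of dimension $i>n/4$. We prove nothing about the conjecture modulo torsion.
\end{enumerate}
\end{remark}

\subsection{Strategy and main obstacles}
Suppose for simplicity that $m=\ell$ is prime. The map $\theta_j$ is evaluation against a product
\[
b=x_1\cup\cdots\cup x_j,\qquad x_i\in H^1(Y,\F_\ell),
\]
where the $x_i$ are the classes of cyclic congruence covers of degree $\ell$ and of level \emph{prime to $\ell$}. Such covers are analogues of the Shimura covering in \cite{Maz}, and they account for the ``congruence homology'' of \cite{CV}. We need two facts about $b$, and we prove them by reducing $Y$ modulo two different primes.
\begin{enumerate}[leftmargin=*]
\item The class $b$ must vanish on all subvarieties of dimension less than $j$, although we have no description of these subvarieties. Our covers remain \'etale in characteristic $\ell$, where a proper scheme has no $\F_\ell$-cohomology above its dimension. So it suffices to take closures in an integral model at $\ell$. Reduction at the coefficient prime was used, in a different way, to study supports by Bloch--Esnault \cite{BE}.
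\item The class $b$ must be nonzero on torsion homology. Even $b\ne0$ is unclear: the natural test for a product of degree one classes is a torus, and $\pi_1(Y)$ contains no copy of $\Z^2$. We find the missing torus in the supersingular locus at an inert prime $p$. The strata of this locus are arranged along a building of dimension $r=\lfloor n/2\rfloor$, and a definite inner form of the unitary group supplies a group $\Lambda\simeq\Z^r$ acting on that building.
\end{enumerate}

More precisely, if $\ell$ is large compared with $p$, then $1$ is not a Frobenius eigenvalue modulo $\ell$ on the higher cohomology of any stratum. This allows us to discard the strata, and gives a commutative square
\[
\begin{tikzcd}
H^j(Y,\Z_\ell)\arrow[r]\arrow[d]&H^j(\Lambda,\Z_\ell)\arrow[d]\\
H^j(Y,\F_\ell)\arrow[r]&H^j(\Lambda,\F_\ell).
\end{tikzcd}
\]
The top arrow is zero by purity. We choose the level of $Y$ so that the bottom arrow is nonzero on $b$. Then $b$ has no integral lift, which is exactly the second fact. The comparison of a Shimura variety with a definite inner form, modulo $\ell$ and along the supersingular locus, is borrowed from the theory of level raising \cite{Rib,BD,LTXZZ}.

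\subsection{Outline of this article}
Sections~\ref{SupportSection}--\ref{ToriSection} can be read in any order.
\begin{itemize}
\item Section~\ref{SupportSection} gives two criteria for a class to vanish on subvarieties of small dimension.
\item Section~\ref{TorsionSection} gives a criterion for a class to be nonzero on torsion homology.
\item Section~\ref{ShimuraSection} studies the action of Frobenius on the supersingular locus.
\item Section~\ref{ToriSection} constructs the group $\Lambda$.
\end{itemize}
We combine them in Section~\ref{ProofSection}.

\subsection{Conventions and notations}
\begin{itemize}[leftmargin=*]
\item Homology is singular homology of complex points. Cohomology with finite or $\ell$-adic coefficients is \'etale cohomology, which over $\CC$ we identify with singular cohomology.
\item Analytic spaces over $\CC_p$ are those of Berkovich, and $|T|$ is the topological space underlying $T$. We identify the prime-to-$p$ \'etale cohomology of a projective scheme with that of its analytification \cite[\S7]{Ber}.
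\item We write $\A_f$ and $\A_{F,f}$ for the finite ad\`eles of $\Q$ and of a number field $F$. A superscript indicates omitted places.
\item For an abelian group $\Lambda$, we write $\Lambda^m$ for the subgroup of $m$-th powers.
\item An endomorphism and its action on cohomology are denoted by the same letter.
\end{itemize}

\section{Specialization and supports}\label{SupportSection}

\subsection{Reduction at the coefficient prime}
\begin{proposition}\label{ArtinSchreier}
Let $\OO$ be the ring of integers of a number field contained in $\CC$, let $\ell$ be a prime, and let $\MM$ be a proper scheme over $\OO\otimes\Z_{(\ell)}$. Then every class $b\in H^j(\MM,\Z/\ell^a)$ restricts to zero on every closed subscheme $Z\subseteq\MM_\CC$ with $\dim Z<j$.
\end{proposition}
\begin{proof}
Choose an isomorphism $\CC\simeq\overline{\Q}_\ell$. Then $Z$ is defined over a finite extension of $\Q_\ell$ containing $\OO$. Let $R$ be the ring of integers of the maximal unramified extension of this field. It is a henselian discrete valuation ring with residue field $\overline{\F}_\ell$. The closure $\mathcal{Z}$ of $Z$ in $\MM_R$ is proper and flat over $R$, so its special fiber $Z_0$ has dimension less than $j$.

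The restriction of $b$ to $Z$ factors through $H^j(\mathcal{Z},\Z/\ell^a)$, which equals $H^j(Z_0,\Z/\ell^a)$ by proper base change. We show that this group vanishes. By d\'evissage we may take $a=1$. The spaces $H^t(Z_0,\OO_{Z_0})$ are finite-dimensional over $\overline{\F}_\ell$, so Frobenius minus the identity is surjective on them. The Artin--Schreier sequence therefore embeds $H^j(Z_0,\F_\ell)$ in $H^j(Z_0,\OO_{Z_0})=0$.
\end{proof}

\subsection{Topological coverings}
The next statement replaces Proposition~\ref{ArtinSchreier} in the proof of Theorem~\ref{ThmB}.

\begin{proposition}\label{Topological}
Let $Y$ be a projective variety over $\CC_p$, and let $m$ be prime to $p$. Suppose that $b\in H^j(Y,\Z/m)$ lies in the image of $H^j(|Y^\an|,\Z/m)$. Then $b$ restricts to zero on every closed subscheme $Z\subseteq Y$ with $\dim Z<j$.
\end{proposition}
\begin{proof}
The restriction comes from $H^j(|Z^\an|,\Z/m)$. This group is zero, because the compact space $|Z^\an|$ has topological dimension at most $\dim Z$ \cite[Proposition 1.2.18]{Ber}.
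\end{proof}

\section{Frobenius eigenvalues and torsion homology}\label{TorsionSection}

\subsection{A retraction onto group cohomology}\label{Retraction}
Let $k$ be an algebraically closed field and $\ell$ a prime invertible in $k$. We fix the following data:
\begin{itemize}[leftmargin=*]
\item a connected scheme $\NN$ locally of finite type over $k$, with an action of a group $\Lambda\simeq\Z^r$;
\item a smooth projective variety $Y$ over $k$, and a $\Lambda$-invariant morphism $u\colon\NN\to Y$;
\item endomorphisms of $\NN$ and of $Y$, both denoted $\Phi$, which commute with $\Lambda$ and with $u$. They are allowed to be semilinear over $k$.
\end{itemize}
When $k=\CC_p$, we also allow $\NN$ to be a connected analytic space mapping to $Y^\an$. We assume:
\begin{enumerate}[label=(F)]
\item\label{F} There is $P\in\Z[T]$ with $\ell\nmid P(1)$ such that $P(\Phi)$ annihilates $H^t(\NN,\Z/\ell^a)$ for all $t,a\ge1$.
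\end{enumerate}

Write $H^*_\Lambda(\NN,-)$ for equivariant \'etale cohomology. There are $\Phi$-equivariant ring homomorphisms
\[
H^*(Y,\Z/\ell^a)\xrightarrow{\ u^*\ }H^*_\Lambda(\NN,\Z/\ell^a)\xleftarrow{\ \Inf\ }H^*(\Lambda,\Z/\ell^a),
\]
where $\Phi$ acts trivially on the right-hand term.

\begin{lemma}\label{RetractionLemma}
For each $j\ge1$ there are homomorphisms
\[
e_a\colon H^j_\Lambda(\NN,\Z/\ell^a)\to H^j(\Lambda,\Z/\ell^a),\qquad a\ge1,
\]
compatible with reduction of coefficients, such that $e_a\circ\Inf=\mathrm{id}$ and $e_a\circ\Phi=e_a$.
\end{lemma}
\begin{proof}
Consider the $\Phi$-equivariant spectral sequence
\[
E_2^{s,t}=H^s\bigl(\Lambda,H^t(\NN,\Z/\ell^a)\bigr)\Longrightarrow H^{s+t}_\Lambda(\NN,\Z/\ell^a).
\]
Since $\NN$ is connected, the row $t=0$ is $H^*(\Lambda,\Z/\ell^a)$ and the edge map is $\Inf$. The operator $P(\Phi)$ acts on this row by the unit $P(1)$, and on every other row by zero. Hence all differentials into the row $t=0$ vanish. So $\Inf$ is injective, and its cokernel in degree $j$ is annihilated by $P(\Phi)^j$. We may therefore define
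\[
e_a=P(1)^{-j}\cdot\Inf^{-1}\circ P(\Phi)^j.
\]
Both identities hold because $\Phi$ is trivial on the image of $\Inf$. The maps are compatible because $P$ does not depend on $a$.
\end{proof}

\subsection{A criterion for torsion}
\begin{proposition}\label{NoLift}
In the setting of Section~\ref{Retraction}, let $j\ge1$ and $x_1,\dots,x_j\in H^1(Y,\F_\ell)$. Suppose that
\begin{enumerate}[label=(\alph*)]
\item $1$ is not an eigenvalue of $\Phi$ on $H^j(Y,\Q_\ell)$;
\item $u^*x_i=\Inf(\xi_i)$ for linearly independent elements $\xi_1,\dots,\xi_j\in\Hom(\Lambda,\F_\ell)$.
\end{enumerate}
Then $x_1\cup\cdots\cup x_j$ is not the reduction of a class in $H^j(Y,\Z_\ell)$.
\end{proposition}
\begin{proof}
The inverse limit of the maps $e_a\circ u^*$ is a homomorphism
\[
\epsilon\colon H^j(Y,\Z_\ell)\to H^j(\Lambda,\Z_\ell)=\textstyle\bigwedge^j\Hom(\Lambda,\Z_\ell).
\]
It vanishes on $(\Phi-1)H^j(Y,\Z_\ell)$, which has finite index by (a). Its target is torsion-free, so $\epsilon=0$. Hence $e_1\circ u^*$ vanishes on the reduction of $H^j(Y,\Z_\ell)$. On the other hand, (b) gives
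\[
e_1u^*(x_1\cup\cdots\cup x_j)=\xi_1\wedge\cdots\wedge\xi_j\ne0.\qedhere
\]
\end{proof}

\begin{lemma}\label{UCT}
Let $Y$ be a complex projective variety, and suppose that $b\in H^j(Y,\F_\ell)$ is not the reduction of a class in $H^j(Y,\Z_\ell)$. Then $\langle b,h\rangle\ne0$ for some torsion class $h\in H_j(Y,\Z)$.
\end{lemma}
\begin{proof}
Otherwise $\langle b,-\rangle$ lifts to a homomorphism $H_j(Y,\Z)\to\Z$. By the universal coefficient theorem, $b$ then differs from the reduction of an integral class by an element of $\Ext(H_{j-1}(Y,\Z),\F_\ell)$. This group is a quotient of $\Ext(H_{j-1}(Y,\Z),\Z)$. So $b$ lifts to $H^j(Y,\Z)$, a contradiction.
\end{proof}

\section{Unitary Shimura varieties and the supersingular locus}\label{ShimuraSection}

\subsection{Set-up}\label{Setup}
Let $X=\Gamma\backslash\BB^n$ be an arithmetic ball quotient with $n\ge2$, and put $r=\lfloor n/2\rfloor$. The classification of arithmetic lattices in $\mathrm{PU}(n,1)$ provides a CM extension $E/F$ and a central simple $E$-algebra $D$ of degree $n+1$, with an involution of the second kind. The associated unitary group has signature $(n,1)$ at one real place of $F$ and is compact at the others. The images of its arithmetic subgroups are commensurable with $\Gamma$.

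Let $G/\Q$ be the group of unitary similitudes with rational multiplier. It is the group of a PEL datum of type A, with algebra $B=D^{\mathrm{op}}$ and module $D$. The symmetric domain of this datum is $\BB^n$ or its complex conjugate. Theorem~\ref{ThmA} is insensitive to conjugating $X$, so we assume that it is $\BB^n$.

Let $\OO\subseteq\CC$ be the ring of integers of the reflex field. Fix an integral structure on the datum, and a neat open compact subgroup $K=\prod_vK_v\subseteq G(\A_f)$ preserving it. For an open subgroup $K'\subseteq K$, let $\MM_{K'}$ be the moduli scheme of polarized abelian varieties with endomorphisms and level $K'$. There is an even integer $N_0$ such that:
\begin{enumerate}[label=(M\arabic*)]
\item For primes $v\nmid N_0$, the datum is unramified at $v$ and $K_v$ is hyperspecial. The scheme $\MM_K$ is smooth and projective over $\OO[1/N_0]$.
\item\label{M2} If $v\nmid N_0$ and $K_v\subseteq K''\subseteq K'\subseteq K$, then $\MM_{K''}\to\MM_{K'}$ is finite \'etale over $\OO\otimes\Z_{(v)}$. It is a $K'/K''$-torsor when $K''$ is normal in $K'$.
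\item\label{M3} The connected components of $\MM_{K'}(\CC)$ are ball quotients, by lattices commensurable with $\Gamma$.
\end{enumerate}
See \cite[\S\S5, 8]{Kot} and \cite[\S\S1.4, 7.2]{Lan}. These references give smoothness and quasi-projectivity. The generic fiber is projective since $\Gamma$ is cocompact, so $\MM_K$ is projective after enlarging $N_0$.

By the Chebotarev density theorem, applied to complex conjugation, we may fix a prime $p\nmid N_0$ which splits completely in $F$ and such that all primes of $F$ above $p$ are inert in $E$. Fix a prime of $\overline{\Q}\subseteq\CC$ above $p$, with residue field $k=\overline{\F}_p$. In the rest of this section $K'$ denotes an open subgroup with $K_p\subseteq K'\subseteq K$, and $\overline{M}_{K'}=\MM_{K'}\otimes k$.

\subsection{Basic uniformization}
The basic locus of $\overline{M}_K$ is nonempty \cite[Theorem 1.6]{ViW}. By our choice of $p$, it is the supersingular locus. Fix a point on it, with abelian variety $A$, and a representative $\eta$ of its prime-to-$p$ level structure.

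Let $I/\Q$ be the group of $B$-linear self-quasi-isogenies of $A$ which preserve the polarization up to a scalar. Its derived group is $\mathrm{Res}_{F/\Q}I_1$, for a special unitary group $I_1$ that is compact at every real place. As $A$ is supersingular, $\eta$ induces an isomorphism $I(\A_f^p)\simeq G(\A_f^p)$. We write
\[
\iota\colon I(\Q)\to G(\A_f^p)
\]
for the resulting embedding.

Let $\mathrm{RZ}$ be the reduced $k$-scheme underlying the Rapoport--Zink space of $A[p^\infty]$. It parametrizes $p$-divisible groups $\mathcal{G}$ with PEL structure, together with a quasi-isogeny $\rho$ from $A[p^\infty]$ to $\mathcal{G}$. The group $I(\Q_p)$ acts on it. A pair $(\mathcal{G},\rho)$ determines an abelian variety $A_\rho$ with $p$-divisible group $\mathcal{G}$, and a $p$-power quasi-isogeny from $A$ to $A_\rho$, again denoted $\rho$. This gives the uniformization morphisms \cite[Chapter 6]{RZ}
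\[
u_{K'}\colon\mathrm{RZ}\to\overline{M}_{K'},\qquad(\mathcal{G},\rho)\mapsto(A_\rho,\rho\circ\eta).
\]
They are compatible with change of $K'$. If $\gamma\in I(\Q)$ is such that $\iota(\gamma)$ lies in $K$ and normalizes $K'$, then
\begin{equation}\label{Equivariance}
u_{K'}(\gamma z)=u_{K'}(z)\cdot\iota(\gamma)^{-1}.
\end{equation}

Decompose $\mathcal{G}$ according to the primes of $F$ above $p$, and apply Morita equivalence. Exactly one such prime $\p$ contributes the unramified unitary Rapoport--Zink space of signature $(n,1)$ over $\Q_p$. The other primes have definite signature and contribute discrete sets. We fix a connected component $\NN$ of $\mathrm{RZ}$, which is thus a connected component of the reduced space for signature $(n,1)$. Its structure is known from Vollaard and Vollaard--Wedhorn.

\begin{theorem}[{\cite[\S3]{Vol}, \cite[\S\S3--4]{VW}}]\label{BT}
The group $I_1$ has rank $r$ over $F_\p$. The stabilizer of $\NN$ in $I(\Q_p)$ is open and contains $J=I_1(F_\p)$. There is a partially ordered set $\LL$ with an action of $J$, and a $J$-equivariant locally finite cover of $\NN$ by closed subschemes $\NN_\lambda$, for $\lambda\in\LL$, such that:
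\begin{enumerate}
\item each $\NN_\lambda$ is smooth, projective and irreducible;
\item $\NN_\lambda\subseteq\NN_\mu$ if and only if $\lambda\le\mu$, and every nonempty intersection $\NN_\lambda\cap\NN_\mu$ has the form $\NN_\nu$;
\item the complex of chains in $\LL$ is the Bruhat--Tits building of $J$.
\end{enumerate}
In particular, this complex is contractible of dimension $r$, and $J$ has finitely many orbits on $\LL$.
\end{theorem}

\subsection{The action of Frobenius}
It is important that the endomorphism of $\NN$ in the next lemma does not depend on the level.

\begin{lemma}\label{Frobenius}
There are a power $q$ of $p$, an endomorphism $\Phi$ of $\NN$, and an endomorphism $\Phi$ of each $\overline{M}_{K'}$, such that:
\begin{enumerate}
\item $\Phi$ commutes with the stabilizer of $\NN$ in $I(\Q_p)$, and with the maps $u_{K'}$;
\item $\Phi$ preserves each $\NN_\lambda$, and acts on it as the Frobenius endomorphism of a model over $\F_q$;
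\item for $\ell\ne p$ and $j\ge1$, the number $1$ is not an eigenvalue of $\Phi$ on $H^j(\overline{M}_{K'},\Q_\ell)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $q=p^{2f}$ such that $A$ and its PEL structure are defined over $\F_q$, with Frobenius endomorphism the scalar $\pi=p^f$. This is possible because $A$ is supersingular. Define an endomorphism of $\mathrm{RZ}$ by
\[
\Phi(\mathcal{G},\rho)=(\mathcal{G}^{(q)},\rho^{(q)}).
\]
Since $\pi$ is a scalar, all endomorphisms of $A[p^\infty]$ are defined over $\F_q$. So $\Phi$ commutes with $I(\Q_p)$.

On a given $\NN_\lambda$, the map $p^c\rho$ is an isogeny for some fixed $c$. Taking its kernel identifies $\NN_\lambda$ with a subvariety of a scheme of finite subgroup schemes of $A[p^\infty]$. The latter scheme is defined over $\F_q$, and its Frobenius endomorphism induces $\Phi$. Hence (2) holds for $\NN_\lambda$ after replacing $q$ by a power. We do this for representatives of the finitely many $J$-orbits. Then (2) holds for all $\lambda$, and so $\Phi$ preserves $\NN$.

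Let $\mathrm{Fr}$ be the $q$-Frobenius endomorphism of $\overline{M}_{K'}$. Functoriality of the relative Frobenius isogeny gives
\[
\mathrm{Fr}(A_\rho,\rho\circ\eta)=\bigl(A_\rho^{(q)},\rho^{(q)}\circ\pi\circ\eta\bigr).
\]
Define $\Phi$ on $\overline{M}_{K'}$ as the composite of $\mathrm{Fr}$ with the action of the central element $\pi^{-1}\in G(\A_f^p)$. The displayed formula then proves (1). This central element acts with finite order and commutes with $\mathrm{Fr}$. So the eigenvalues in (3) have absolute value $q^{j/2}$, by Deligne \cite{Del}.
\end{proof}

\begin{proposition}\label{Annihilator}
There are $P\in\Z[T]$ and a positive integer $N_1$, divisible by $pP(1)$, such that $P(\Phi)$ annihilates $H^t(\NN,\Z/\ell^a)$ for all primes $\ell\nmid N_1$ and all $t,a\ge1$.
\end{proposition}
\begin{proof}
Put
\[
Q(T)=\prod_\lambda\prod_{t\ge1}\det\bigl(T-\Phi\mid H^t(\NN_\lambda,\Q_\ell)\bigr),
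\]
where $\lambda$ runs through representatives of $J\backslash\LL$. By \cite{Del}, this polynomial has integer coefficients, does not depend on $\ell\ne p$, and satisfies $Q(1)\ne0$. By Gabber \cite{Gab}, the $\Z_\ell$-cohomology of a smooth projective variety is torsion-free for almost all $\ell$. Let $P=Q^{r+1}$. Let $N_1$ be the product of $p|P(1)|$ with the finitely many primes $\ell$ for which some $H^*(\NN_\lambda,\Z_\ell)$ has torsion.

Suppose $\ell\nmid N_1$, and write $R=\Z/\ell^a$. Then $H^t(\NN_\lambda,R)=H^t(\NN_\lambda,\Z_\ell)\otimes R$. By the Cayley--Hamilton theorem and $J$-equivariance, $Q(\Phi)$ annihilates this group for all $\lambda\in\LL$ and $t\ge1$.

Consider the augmented cochain complex of sheaves on $\NN$
\[
0\to R\to\prod_{\lambda_0}R_{\NN_{\lambda_0}}\to\prod_{\lambda_0<\lambda_1}R_{\NN_{\lambda_0}}\to\cdots\to\prod_{\lambda_0<\cdots<\lambda_r}R_{\NN_{\lambda_0}}\to0,
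\]
in which the products are locally finite. Its stalk at a geometric point $z$ computes the reduced cohomology of the finite partially ordered set $\{\lambda\colon z\in\NN_\lambda\}$. This set has a least element by Theorem~\ref{BT}(2), so the complex is exact. We obtain a $\Phi$-equivariant spectral sequence
\[
E_1^{s,t}=\prod_{\lambda_0<\cdots<\lambda_s}H^t(\NN_{\lambda_0},R)\Longrightarrow H^{s+t}(\NN,R),\qquad0\le s\le r.
\]
The row $t=0$ is the cochain complex of the building, so $E_2^{s,0}=0$ for $s>0$. The other rows are annihilated by $Q(\Phi)$. Hence $Q(\Phi)^{r+1}$ annihilates the cohomology of $\NN$ in positive degrees.
\end{proof}

\section{Tori and congruence subgroups}\label{ToriSection}

\subsection{Construction of the group \texorpdfstring{$\Lambda$}{Lambda}}
We use the following theorem of Chevalley.

\begin{theorem}[{\cite[Th\'eor\`eme 1]{Che}}]\label{Chevalley}
Let $\mathcal{E}$ be a finitely generated subgroup of the multiplicative group of a number field, and let $m,c\ge1$. There is an integer $d\ge1$, prime to $c$, such that every $x\in\mathcal{E}$ with $x\equiv1\pmod d$ lies in $\mathcal{E}^m$.
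\end{theorem}

\begin{lemma}\label{Tori}
Let $H$ be a connected semisimple group over a totally real field $F$, compact at all real places. Let $\p$ be a prime of $F$, and let $r$ be the rank of $H$ over $F_\p$. For every open compact subgroup $U\subseteq H(\A_{F,f}^\p)$, the group $H(F)\cap U$ contains a subgroup $\Lambda\simeq\Z^r$ with the following property. For every finite set $\Sigma$ of rational primes and every finite index subgroup $\Lambda'\subseteq\Lambda$, there is an open subgroup $U'\subseteq H(\A_{F,f}^\Sigma)$ with $\Lambda\cap U'\subseteq\Lambda'$.
\end{lemma}
\begin{proof}
By weak approximation for the variety of maximal tori \cite[\S7.1]{PR}, there is a maximal $F$-torus $T\subseteq H$ of rank $r$ over $F_\p$. It is anisotropic at the real places, and hence over $F$. By the unit theorem for tori \cite[Theorem 5.12]{PR}, the group $T(F)\cap U$ is finitely generated of rank $r$. Let $\Lambda$ be a torsion-free subgroup of finite index.

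Over a splitting field $F'$, we can view $\Lambda$ as a subgroup of a product $\mathcal{E}\times\cdots\times\mathcal{E}$, with $\mathcal{E}\subseteq F'^\times$ finitely generated. The quotient of this product by $\Lambda'$ is a finitely generated abelian group, and contains the finite group $\Lambda/\Lambda'$. So there is $m$ such that $\Lambda\cap(\mathcal{E}^m\times\cdots\times\mathcal{E}^m)\subseteq\Lambda'$. By Theorem~\ref{Chevalley}, $\Lambda'$ is then open in $\Lambda$ for the topology induced by $T(\A_{F,f}^\Sigma)$. As $T$ is closed in $H$, this is also the topology induced by $H(\A_{F,f}^\Sigma)$.
\end{proof}

\section{Proof of the main theorems}\label{ProofSection}

\subsection{Arithmetic ball quotients}
\begin{proof}[Proof of Theorem~\ref{ThmA}]
We keep the notation of Section~\ref{ShimuraSection}.

\emph{Step 1: choices independent of $m$.} Apply Lemma~\ref{Tori} to $I_1$ and $\p$. By Theorem~\ref{BT}, if $U$ is small enough, then the resulting group $\Lambda\simeq\Z^r$ stabilizes $\NN$ and satisfies $\iota(\Lambda)\subseteq K$.

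Smoothness and properness identify the connected components of $\overline{M}_{K'}$ with those of $\MM_{K'}(\CC)$. Let $X_K=\Gamma_K\backslash\BB^n$ be the component of $\MM_K(\CC)$ corresponding to the one that contains $u_K(\NN)$. By \ref{M3}, the variety $X'=(\Gamma\cap\Gamma_K)\backslash\BB^n$ is a finite \'etale cover of both $X$ and $X_K$. Let $d$ be its degree over $X_K$, and put
\[
N=N_0\cdot N_1\cdot d!.
\]

\emph{Step 2: the cohomology classes.} Let $m$ be prime to $N$. By Lemma~\ref{Tori}, there is an open normal subgroup $K''\subseteq K$, containing $K_v$ for all $v\mid pm$, such that $\Lambda\cap\iota^{-1}(K'')\subseteq\Lambda^m$. Put $K'=\iota(\Lambda)K''$. A basis of $\Lambda$ gives a surjection
\[
K'/K''\simeq\Lambda/\bigl(\Lambda\cap\iota^{-1}(K'')\bigr)\twoheadrightarrow\Lambda/\Lambda^m\simeq(\Z/m)^r.
\]
Pushing out the torsor $\MM_{K''}\to\MM_{K'}$ along the $r$ coordinates, we get classes
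\[
x_1,\dots,x_r\in H^1(\MM_{K'},\Z/m).
\]
By \ref{M2}, they are defined on the smooth projective model over $\OO\otimes\Z_{(v)}$, for every $v\mid pm$.

Let $\overline{Y}$ be the component of $\overline{M}_{K'}$ containing $u_{K'}(\NN)$, and let $Y_0$ be the corresponding component of $\MM_{K'}(\CC)$. It is a finite \'etale cover of $X_K$. For $1\le j\le r$, define
\[
b_j=x_1\cup\cdots\cup x_j,\qquad\theta_j^0=\langle b_j,-\rangle\colon H_j(Y_0,\Z)\to\Z/m.
\]

\emph{Step 3: property (i) for $Y_0$.} Let $\ell\mid m$. By Proposition~\ref{ArtinSchreier}, the $\ell$-primary part of $b_j$ restricts to zero on every closed $Z\subseteq Y_0$ of dimension less than $j$. As this holds for all $\ell\mid m$, the map $\theta_j^0$ vanishes on $N_{j-1}H_j(Y_0,\Z)$.

\emph{Step 4: property (ii) for $Y_0$.} Let $\ell\mid m$. We apply Proposition~\ref{NoLift} to $u=u_{K'}\colon\NN\to\overline{Y}$. This map is $\Lambda$-invariant by \eqref{Equivariance}. The endomorphism $\Phi$ preserves $\overline{Y}$, since it commutes with $u$. Assumption~\ref{F} holds by Proposition~\ref{Annihilator}, and hypothesis (a) holds by Lemma~\ref{Frobenius}(3).

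The map $u_{K''}$ is a lift of $u$, so it trivializes the pullback to $\NN$ of the torsor $\overline{M}_{K''}\to\overline{M}_{K'}$. By \eqref{Equivariance}, the action of $\Lambda$ on this trivial torsor is given, up to inversion, by $\iota\colon\Lambda\to K'/K''$. Hence, modulo $\ell$, we have $u^*x_i=\pm\Inf(\xi_i)$, where $\xi_1,\dots,\xi_r$ is the basis of $\Hom(\Lambda,\F_\ell)$ dual to our basis of $\Lambda$. This is hypothesis (b).

We conclude that $b_j\bmod\ell$ does not lift to $H^j(\overline{Y},\Z_\ell)$. By smooth and proper base change at $p$, it does not lift to $H^j(Y_0,\Z_\ell)$ either. By Lemma~\ref{UCT}, some torsion class $h$ satisfies $\theta_j^0(h)\not\equiv0\pmod\ell$. Thus the image of the torsion subgroup lies in no maximal subgroup of $\Z/m$, and so it equals $\Z/m$.

\emph{Step 5: passage to a cover of $X$.} Let $Y$ be a connected component of $X'\times_{X_K}Y_0$. It is a finite \'etale cover of $X$. The projection $g\colon Y\to Y_0$ has degree at most $d$, and this degree is therefore prime to $m$. Put $\theta_j=\theta_j^0\circ g_*$.

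Property (i) holds because $g_*$ maps $N_{j-1}H_j(Y,\Z)$ into $N_{j-1}H_j(Y_0,\Z)$. If $h\in H_j(Y_0,\Z)$ is torsion, then so is its transfer $g^!h\in H_j(Y,\Z)$, and $\theta_j(g^!h)=\deg(g)\,\theta_j^0(h)$. This gives property (ii).
\end{proof}

\subsection{Quotients of Drinfeld's space}
We use two results of Schneider--Stuhler. Let $\Phi\in\mathrm{Gal}(\overline{L}/L)$ be a geometric Frobenius element.

\begin{theorem}[{\cite[\S3, Theorem 1; \S5, Theorem 4]{SS}}]\label{SchneiderStuhler}
Let $\ell\ne p$.
\begin{enumerate}
\item The space $\Omega_{\CC_p}$ is connected. The group $H^t(\Omega_{\CC_p},\Z/\ell^a)$ vanishes for $t>n$, and $\Phi$ acts on it by the scalar $q^t$.
\item For every torsion-free cocompact lattice $\Delta$, the Betti numbers of $X_\Delta$ in degrees other than $n$ are those of $\mathbb{P}^n$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
Since $n\ge2$, the lattice $\Delta$ is arithmetic \cite[Chapter IX]{Mar}. That is, it is commensurable with a group $H(F)\cap U$ as in Lemma~\ref{Tori}, with $H(F_\p)\simeq\mathrm{PGL}_{n+1}(L)$. Intersecting the subgroup given by that lemma with $\Delta$, we obtain $\Lambda\simeq\Z^n$ inside $\Delta$.

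Let $m$ be prime to $N$. By the same lemma, there is a normal subgroup $\Delta''\subseteq\Delta$ of finite index with $\Lambda\cap\Delta''\subseteq\Lambda^m$. Put $\Delta'=\Lambda\Delta''$ and $Y=X_{\Delta'}\otimes_L\CC_p$, which is a connected finite \'etale cover of $X$. The surjection
\[
\Delta'\twoheadrightarrow\Delta'/\Delta''\twoheadrightarrow\Lambda/\Lambda^m\simeq(\Z/m)^n
\]
defines classes $x_1,\dots,x_n\in H^1(Y,\Z/m)$. For $1\le j\le n-1$, let $\theta_j$ be evaluation against $x_1\cup\cdots\cup x_j$.

The uniformization $u\colon\Omega_{\CC_p}\to Y^\an$ is a topological covering with group $\Delta'$. So the classes $x_i$, and their products, come from $|Y^\an|$. Proposition~\ref{Topological} gives property (i).

For property (ii), let $\ell\mid m$ and apply Proposition~\ref{NoLift} to $u$. By Theorem~\ref{SchneiderStuhler}(1), assumption~\ref{F} holds with $P(T)=\prod_{t=1}^n(T-q^t)$. By Theorem~\ref{SchneiderStuhler}(2), the space $H^j(Y,\Q_\ell)$ is zero for odd $j<n$, and is spanned by a power of an ample class for even $j<n$. In the latter case $\Phi$ acts by $q^{j/2}\ne1$, which proves hypothesis (a). Hypothesis (b) holds by the definition of the $x_i$. Lemma~\ref{UCT} now shows that $\theta_j\bmod\ell$ is nonzero on the torsion subgroup for every $\ell\mid m$, as required.
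\end{proof}

\end{document}
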